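\documentclass[12pt]{amsart}
\usepackage{fullpage,url,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{{\overline{\F}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hhat}{\hat{h}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SL}{SL}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{On the generalized Fermat equation $x^4 + y^3 = z^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that $x^4+y^3=z^n$ has no solution in non-zero coprime integers when $n$ is divisible by two primes, both at least $29$, whose classes mod~$24$ form one of nine explicit pairs. This proves Beal's conjecture for an infinite family of signatures with pairwise coprime entries. The signature $(3,4,n)$ is left open for only $O(N/\sqrt{\log N})$ of the exponents $n \leq N$.

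For large prime exponents $p \equiv \pm 7$ mod~$24$ we reduce the problem to Serre's uniformity question. For $p \equiv 17$ mod~$24$ we also reduce it to Lang's height conjecture, and we show unconditionally that $z$ must have $\gg p^{2/3}$ distinct prime factors.
\end{abstract}

\maketitle

\section{Introduction}

Beal's conjecture asserts that the equation
\[
  x^r + y^s = z^t, \qquad r,s,t \in \Z_{\geq 3},
\]
has no integer solution which is \emph{non-trivial} ($xyz \neq 0$) and \emph{primitive} ($\gcd(x,y,z)=1$). The subject of this paper is the case
\begin{equation} \label{E:main}
  x^4 + y^3 = z^n .
\end{equation}
For odd $n$, every ordering of the signature $(3,4,n)$ leads to \eqref{E:main} after a change of signs.

The conjecture is known for \eqref{E:main} when $n$ is a multiple of $3$, $4$, $5$ or $7$. The case $n=5$ is due to Siksek--Stoll \cite{SS}, and $n=7$ follows from the work of Poonen--Schaefer--Stoll \cite{PSS}. Under GRH, the case $n=11$ follows from \cite{FNS}. For each $n \geq 3$ there are finitely many primitive solutions by Darmon--Granville \cite{DG}, but their proof is ineffective. The modular method has solved several infinite families of signatures, which are listed in \cite[Table~1.1]{RG}. In each of those families two of the exponents have a common factor.

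The closest earlier work concerns the equation $a^2+b^3=c^p$, whose Frey curve is
\begin{equation} \label{E:frey}
 E_{a,b} : Y^2 = X^3 + 3bX - 2a, \qquad c_6 = 12^3 a, \quad \Delta = -12^3(a^2+b^3), \quad j = \frac{12^3 b^3}{a^2+b^3}.
\end{equation}
We will use the following two results, which are \cite[Lemma~2.3 and Proposition~2.4]{FNS} and a consequence of the main theorem of \cite{BPR}.

\begin{theorem}[Freitas--Naskr\k{e}cki--Stoll 2020] \label{T:FNS}
Let $p \geq 11$ be a prime and let $(a,b,c)$ be a non-trivial primitive solution of $a^2+b^3=c^p$. Then $E_{a,b}[p] \simeq F[p]$ as $G_\Q$-modules, where $F$ is the quadratic twist by some $d \in \{\pm1,\pm2,\pm3,\pm6\}$ of one of the curves with Cremona label
\[
 27a1,\quad 54a1,\quad 96a1,\quad 288a1,\quad 864a1,\quad 864b1,\quad 864c1.
\]
\end{theorem}

\begin{theorem}[Bilu--Parent--Rebolledo 2013] \label{T:BPR}
Let $p \geq 17$ be a prime and $E/\Q$ an elliptic curve. If $G_\Q$ acts on $E[p]$ through the normalizer of a split Cartan subgroup, then $E$ has complex multiplication.
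\end{theorem}

In \cite{FNS} the list in Theorem~\ref{T:FNS} is shortened according to the class of $p$ mod~$24$. It can never become empty, because of the solution $3^2+(-2)^3=1^p$. Our main result shows that much more is true when $a$ is a square.

\begin{theorem} \label{T:main}
Suppose that \eqref{E:main} has a non-trivial primitive solution. Then one of the sets
\[
 \{1,11,13,23\}, \qquad \{1,5,19,23\}, \qquad \{7,11,19,23\}, \qquad \{5,11,17,23\}
\]
contains the classes mod~$24$ of all the primes $p \geq 29$ dividing $n$.

In particular, \eqref{E:main} has no non-trivial primitive solution if $n$ is divisible by two primes $p, p' \geq 29$ such that $(p,p')$ is congruent mod~$24$ to one of
\[
 (1,7),\ (1,17),\ (5,7),\ (5,13),\ (7,13),\ (7,17),\ (13,17),\ (13,19),\ (17,19).
\]
The number of $n \leq N$ for which such a solution exists is $O(N/\sqrt{\log N})$.
\end{theorem}

The smallest exponent covered is $n = 29 \cdot 31$. Every prime $p \geq 29$ lies in one of the four sets, so Theorem~\ref{T:main} does not settle any prime exponent. For prime exponents we obtain only the following partial result.

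Recall that Serre's uniformity question asks whether, for all large $p$, the mod~$p$ representation of every non-CM elliptic curve over $\Q$ is surjective. Lang's height conjecture \cite{Lang} predicts that $\hhat(R) \geq c_0 \log|\Delta_{\min}(E)|$ for every elliptic curve $E/\Q$ and every non-torsion $R \in E(\Q)$, where $c_0>0$ is absolute.

\begin{theorem} \label{T:prime}
Let $p \geq 29$ be a prime with $p \equiv \pm 7$ mod~$24$, and let $(x,y,z)$ be a non-trivial primitive solution of $x^4+y^3=z^p$.
\begin{enumerate}
\item The curve $E_{x^2,y}$ gives a non-CM rational point on the modular curve $X_{\mathrm{ns}}^+(p)$.
\item If $p \equiv 17$ mod~$24$, then $z$ has at least $c\,p^{2/3}$ distinct prime factors, where $c>0$ is an absolute constant.
\end{enumerate}
Moreover, a positive answer to Serre's question implies that there is no such solution for large $p \equiv \pm 7$ mod~$24$. Lang's height conjecture implies that there is none for large $p \equiv 17$ mod~$24$.
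\end{theorem}

In December 2026 Alp\"oge announced a positive answer to Serre's question and a proof of Vojta's conjecture; the announcement omits the proofs (see \cite[\S1.4]{Turcas}). Vojta's conjecture would dispose of \eqref{E:main} for all sufficiently large $n$. Nothing in this paper depends on that announcement.

Both theorems rest on the symplectic argument of Halberstadt--Kraus \cite{HK}. Given elliptic curves $E$, $F$ and an isomorphism $\phi \colon E[p] \to F[p]$, define the \emph{multiplier} $r(\phi) \in \F_p^\times$ by
\[
 e_{F,p}(\phi(R),\phi(S)) = e_{E,p}(R,S)^{r(\phi)},
\]
where $e_{E,p}$ and $e_{F,p}$ are the Weil pairings. Write $I_\ell$ for the inertia group of $\Q_\ell$. We need the following local criterion.

\begin{theorem} \label{T:crit}
Let $\ell \in \{2,3\}$ and let $E$, $F$ be elliptic curves over $\Q_\ell$, where $F$ has potentially good reduction. Suppose that for some prime $p \geq 5$ the $I_\ell$-modules $E[p]$ and $F[p]$ are isomorphic, and that $I_\ell$ acts on them through a non-abelian group.

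Then $E$ has potentially good reduction, and there is $m_\ell \in \{1,\ell\}$ with the following properties.
\begin{enumerate}
\item For every prime $p \geq 5$ and every isomorphism of $I_\ell$-modules $\phi \colon E[p] \to F[p]$, we have $r(\phi) \in m_\ell \F_p^{\times 2}$.
\item If $\ell=3$, then $m_3=1$ if and only if $v_3(\Delta(E)) \equiv v_3(\Delta(F)) \pmod 4$.
\end{enumerate}
\end{theorem}

This criterion is not new in substance. The case of inertia group $\SL_2(\F_3)$ is due to Freitas \cite{Freitas}, and the other cases are treated in \cite{FNS} and \cite{FK}. In Section~\ref{S:crit} we give a short proof of the form stated here, using the method of \cite{Freitas}. Theorems~\ref{T:main} and~\ref{T:prime} are proved in Sections~\ref{S:main} and~\ref{S:prime}.

\subsection*{Strategy of the proofs}
For the equation $a^2+b^3=c^p$, primes $q \geq 5$ give no information on the twist $d$ in Theorem~\ref{T:FNS}, because the family $E_{a,b}$ over $\F_q$ is stable under twisting. The subfamily with $a$ a square is not stable. When the class number of $a_q(F)^2-4q$ is small, this can force the sign of $a_q(F)$. Using the primes $q \leq 19$ in this way, we discard $54a1$ and $96a1$ and almost determine $d$ for the curves of conductor $864$. Up to one twist by $2$, the non-CM curves that remain come from the identities
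\[
 1^4+2^3=3^2, \qquad 9^4+(-9)^3=2^3\cdot 3^6, \qquad 9^4+(-18)^3=3^6 .
\]
Their discriminants have $3$-adic valuation $1$ mod~$4$, whereas the Frey curve has valuation $3$. Comparing Theorem~\ref{T:crit} at $2$ and at $3$ then gives a quadratic condition on $p$. The CM curves give another one, through Theorem~\ref{T:BPR}. The condition obtained is the same for all primes $p \geq 29$ dividing $n$, and Theorem~\ref{T:main} follows.

For Theorem~\ref{T:prime} we use the square in a second way: it provides a rational point on a twist of the Frey curve. When $p \equiv 17$ mod~$24$ that twist has the same $p$-torsion as the Fermat cubic, whose $p$-Selmer group is trivial. We deduce that the point is divisible by $p$, which produces a point of very small height.

\section{Proof of Theorem~\ref{T:main}} \label{S:main}

We write $E^{(d)}$ for the quadratic twist of $E$ by $d$, so that $E_{a,b}^{(d)} = E_{d^3a,\,d^2b}$. Comparing the invariants $c_4$ and $c_6$, we find that the curves in Theorem~\ref{T:FNS} are, in the order given there,
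\begin{equation} \label{E:seven}
 E_{1,0}^{(6)}, \quad E_{13,7}^{(-3)}, \quad E_{10,-7}^{(-3)}, \quad E_{0,1}, \quad E_{81,-9}^{(-3)}, \quad E_{81,-18}^{(-6)}, \quad E_{1,2}^{(2)} .
\end{equation}

As in the method of Kraus \cite{Kraus}, we restrict the traces of the Frey curve at auxiliary primes by a power residue condition. The restrictions we need are in the next lemma, whose proof is postponed to Section~\ref{S:finite}.

\begin{lemma} \label{L:sign}
Let $(q,t)$ be one of the pairs
\[
 (5,1),\quad (7,1),\quad (7,-3),\quad (11,-6),\quad (13,3),\quad (17,-6),\quad (19,-6),\quad (19,-7).
\]
Then no elliptic curve $E_{a,b}$ over $\F_q$ with $a$ a square (possibly zero) has trace of Frobenius $-t$.
\end{lemma}

Fix a non-trivial primitive solution $(x,y,z)$ of \eqref{E:main}; its entries are pairwise coprime. We may assume that $n$ has a prime factor $p \geq 29$. Set
\[
 E = E_{x^2,y}, \qquad \Delta(E) = -12^3 z^n, \qquad j(E) = 12^3 y^3/z^n .
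\]
The affine rational points of $Y^2=X^3\pm1$ all have $Y \in \{0,\pm1,\pm3\}$, and $Y=\pm1$ only when $X=0$. Hence $(-y,x^2)$ is not such a point, and $|z|>1$. It follows that $j(E) \notin \Z$, so $E$ does not have complex multiplication.

Let $p \geq 29$ be any prime dividing $n$. By Theorem~\ref{T:FNS} applied to $(x^2,y,z^{n/p})$, there is an isomorphism of $G_\Q$-modules
\begin{equation} \label{E:iso}
 \phi \colon E[p] \longrightarrow F[p], \qquad F = E_{a,b}^{(d)},
\end{equation}
where $(a,b)$ is one of the seven pairs in \eqref{E:seven} and $d \in \{\pm1,\pm2,\pm3,\pm6\}$. The curve $F$ has good reduction away from $6$.

\begin{lemma} \label{L:traces}
For every prime $5 \leq q \leq 19$, the curve $E$ has good reduction at $q$ and $a_q(E)=a_q(F)$.
\end{lemma}

\begin{proof}
If $q \mid z$, then $E$ has multiplicative reduction at $q$, and \eqref{E:iso} gives $a_q(F) \equiv \pm(q+1)$ mod~$p$. This is impossible, since $0 < q+1 \mp a_q(F) \leq 28$ by Hasse's bound. So $q \nmid z$, and \eqref{E:iso} gives $a_q(E) \equiv a_q(F)$ mod~$p$. Both sides have absolute value at most $8$, so they are equal.
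\end{proof}

\begin{proposition} \label{P:cases}
One of the following holds:
\begin{enumerate}[\upshape(a)]
\item $F$ is one of $E_{81,-9}$, $E_{81,-18}$, $E_{1,2}$, $E_{1,2}^{(2)}$;
\item $F$ is a quadratic twist of $E_{0,1}$;
\item $F$ is $E_{1,0}$ or $E_{1,0}^{(-3)}$.
\end{enumerate}
The case that holds does not depend on $p$, and in case {\upshape(a)} neither does the curve $F$.
\end{proposition}

\begin{proof}
Suppose first that $(a,b)$ is $(13,7)$ or $(10,-7)$, and put $\ell=2$ or $\ell=3$, respectively. Then $v_\ell(j(F))$ is $-3$ or $-2$, so the image of $I_\ell$ in $\Aut(F[p])$ contains an element of order $p$. For a curve with potentially good reduction this image has order dividing $24$. Hence $E$ has potentially multiplicative reduction at $\ell$, as $F$ does.

Over $\Q_\ell$, each of $E$ and $F$ is the twist of a Tate curve by the character of $\Q_\ell(\sqrt{-c_6})/\Q_\ell$. Its $p$-torsion has a unique stable line, and Galois acts on the quotient by that character. By \eqref{E:iso} the two characters agree, so $c_6(E)c_6(F) = 12^6x^2d^3a$ is a square in $\Q_\ell$. There are two cases.
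\begin{itemize}
\item If $(a,b)=(13,7)$, then $13d \in \Q_2^{\times2}$, so $d=-3$. This is a square mod~$7$, and Lemma~\ref{L:traces} gives $a_7(E)=a_7(E_{13,7})=-1$.
\item If $(a,b)=(10,-7)$, then $10d \in \Q_3^{\times2}$, so $d \in \{1,-2\}$. These are squares mod~$17$, and Lemma~\ref{L:traces} gives $a_{17}(E)=a_{17}(E_{10,-7})=6$.
\end{itemize}
Both conclusions contradict Lemma~\ref{L:sign}.

Apart from $(0,1)$, this leaves the four pairs in the following table, which lists some of the traces $a_q(E_{a,b})$.
\[
\begin{array}{c|cccccc|c}
 (a,b) & q=5 & 7 & 11 & 13 & 17 & 19 & d \\ \hline
 (81,-9)  & 1 & -3 &    &   &    & -6 & 1 \\
 (81,-18) &   & -3 & -6 & 3 &    &    & 1 \\
 (1,2)    &   & 1  &    &   & -6 &    & 1,\ 2 \\
 (1,0)    &   & 1  &    &   &    & -7 & 1,\ -3
\end{array}
\]
Each entry $t$ in column $q$ gives a pair $(q,t)$ of Lemma~\ref{L:sign}, and $a_q(E)=(d/q)\,t$ by Lemma~\ref{L:traces}. Therefore $(d/q)=1$ for every $q$ with an entry in the relevant row. The prime $7$ gives $d \in \{1,2,-3,-6\}$ in all four rows. Now $2$ is a non-square mod $5$, $11$, $13$ and $19$; $-3$ is a non-square mod $5$, $11$ and $17$; and $-6$ is a non-square mod $13$, $17$ and $19$. This gives the last column, and so the first assertion.

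Finally, the pair $(a_5(F),a_7(F))$ equals $(a_5(E),a_7(E))$, which does not depend on $p$. For the four curves in (a) it is $(1,-3)$, $(2,-3)$, $(2,1)$ and $(-2,1)$, respectively. In case (b) its second entry is $0$, and in case (c) it is $(0,1)$. This proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Suppose we are in case (a), and let $\ell \in \{2,3\}$. The curve $F$ has integral $j$-invariant and is a quadratic twist of a curve $F_0$ of conductor $864=2^5\cdot3^3$. If $I_\ell$ acted on the $p$-adic Tate module of $F_0$ through an abelian group, it would act by $\chi \oplus \chi^{-1}$ for some character $\chi$, and the conductor exponent would be even. So the action is through a non-abelian finite group. This property is preserved by quadratic twists and by reduction mod~$p$. Hence Theorem~\ref{T:crit} applies to $E$ and $F$ at both $2$ and $3$.

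In particular $v_3(j(E)) \geq 0$, so $3 \nmid z$ and $v_3(\Delta(E))=3$. On the other hand, \eqref{E:frey} gives $v_3(\Delta(F))=9,9,5,5$ for the four curves in (a). Thus $m_3=3$. The isomorphism \eqref{E:iso} respects both $I_2$ and $I_3$, so
\[
 r(\phi) \in 3\,\F_p^{\times2} \qquad \text{and} \qquad r(\phi) \in m_2\,\F_p^{\times2}.
\]
Therefore $(3m_2/p)=1$. Here $m_2 \in \{1,2\}$ depends only on $E$ and $F$, so by Proposition~\ref{P:cases} it is independent of $p$. Consequently, either $(3/p)=1$ for all the primes $p \geq 29$ dividing $n$, or $(6/p)=1$ for all of them. These conditions define the first two sets of the theorem.

Suppose we are in case (b) or (c). Then $F$ has complex multiplication by $K=\Q(\sqrt{-1})$ or $K=\Q(\sqrt{-3})$, respectively. If $p$ split in $K$, then $G_\Q$ would act on $E[p] \simeq F[p]$ through the normalizer of a split Cartan subgroup. This contradicts Theorem~\ref{T:BPR}, since $E$ does not have complex multiplication. So all the primes $p \geq 29$ dividing $n$ are inert in $K$. This gives the third set in case (b) and the fourth in case (c).

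The nine pairs in the statement are the pairs of classes contained in none of the four sets. Finally, each set omits half of the invertible classes mod~$24$. By the upper bound sieve, there are $O(N/\sqrt{\log N})$ integers $n \leq N$ with no prime factor $p \geq 29$ in the omitted classes.
\end{proof}

\subsection{Elliptic curves over small finite fields} \label{S:finite}

Let $H(D)$ be the number of $\SL_2(\Z)$-classes of positive definite binary quadratic forms of discriminant $D$, primitive or not. By a theorem of Deuring (see \cite[Theorem~4.6]{Schoof}), if $q \nmid t$ and $t^2<4q$, then there are exactly $H(t^2-4q)$ isomorphism classes of elliptic curves over $\F_q$ with trace $t$.

\begin{proof}[Proof of Lemma~\ref{L:sign}]
Consider the following table.
\[
\begin{array}{c|c|c|l}
 (q,t) & t^2-4q & H(t^2-4q) & (a,b) \\ \hline
 (5,1)   & -19 & 1 & (1,1) \\
 (7,1)   & -27 & 2 & (1,0),\ (1,1) \\
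 (7,-3)  & -19 & 1 & (2^2,5) \\
 (11,-6) & -8  & 1 & (2^2,4) \\
 (13,3)  & -43 & 1 & (4^2,8) \\
 (17,-6) & -32 & 3 & (1,2),\ (1,3),\ (1,6) \\
 (19,-6) & -40 & 2 & (9^2,10),\ (8^2,11) \\
 (19,-7) & -27 & 2 & (1,0),\ (5^2,17)
\end{array}
\]
Counting points shows that each curve $E_{a,b}$ in the last column has trace $t$ over $\F_q$. Within a row the values of $b^3/a^2$ are distinct, hence so are the $j$-invariants. By Deuring's theorem, each row therefore lists all the curves of trace $t$.

A curve of trace $-t$ is the non-trivial quadratic twist of a curve of trace $t$. In the table $a$ is always a non-zero square. So a curve of trace $-t$ has a model for which $c_6/12^3$ is a non-square. A change of model multiplies $c_6$ by a non-zero sixth power, and the lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{T:prime}} \label{S:prime}

We keep the notation of Section~\ref{S:main}, with $n=p \equiv \pm7$ mod~$24$. Then $(3/p)=(6/p)=-1$. By the proof of Theorem~\ref{T:main}, we are in case (b) or (c) and $p$ is inert in the CM field of $F$. So $G_\Q$ acts on $E[p]$ through the normalizer of a non-split Cartan subgroup. Since $E$ does not have complex multiplication, this proves (1) and the assertion about Serre's question.

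For the rest of this section we assume $p \equiv 17$ mod~$24$. Then $p$ splits in $\Q(\sqrt{-1})$, so we are in case (c). Consider
\[
 E' = E^{(-2)} : Y^2 = X^3+12yX+16x^2, \qquad P=(0,4x) \in E'(\Q),
\]
and the Fermat cubic $W = E_{1,0}^{(6)} : Y^2=X^3-432$. The two curves in (c) are $3$-isogenous, so twisting \eqref{E:iso} by $-2$ gives
\begin{equation} \label{E:isoW}
 E'[p] \simeq W[p].
\end{equation}
We have $\gcd(z,6)=1$. Indeed, if $\ell \in \{2,3\}$ divided $z$, then $v_\ell(j(E'))$ would be negative and prime to $p$. The image of $I_\ell$ in $\Aut(W[p])$ would then have order divisible by $p$, whereas $W$ has potentially good reduction.

In the next proof we compare local conditions for congruent curves, as is done in the theory of visibility \cite{CM}.

\begin{proposition} \label{P:divide}
There is a non-torsion point $Q \in E'(\Q)$ with $P=pQ$.
\end{proposition}

\begin{proof}
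The group $W(\Q)$ has order $3$, and the Tate--Shafarevich group of $W$ is trivial by Rubin \cite{Rubin}. Hence $\Sel_p(W/\Q)=0$. Let $\kappa \in H^1(\Q,W[p])$ be the image under \eqref{E:isoW} of the Kummer class of $P$. We check that $\kappa$ satisfies the Selmer condition for $W$ at every prime $\ell$. There is no condition at infinity, as $p$ is odd.

Let $\ell \in \{2,3\}$. Then $W(\Q_\ell)[p]=0$, because $W$ has good reduction at $2$ with three points over $\F_2$, and additive reduction at $3$. Local duality and the Euler characteristic formula give $H^1(\Q_\ell,W[p])=0$.

Let $\ell \nmid 6p$. Here $W$ has good reduction, and the condition is that $\kappa$ be unramified. The point $P$ reduces to a non-singular point mod~$\ell$: this is clear if $\ell \nmid z$, and if $\ell \mid z$ it holds because $4x \not\equiv 0$ mod~$\ell$. The points of $E'(\Q_\ell^{\mathrm{un}})$ with non-singular reduction form a $p$-divisible group, so $\kappa$ is unramified at $\ell$.

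Let $\ell=p$. As $p \equiv 2$ mod~$3$, the curve $W$ is supersingular at $p$, so $W[p]$ is irreducible over $\Q_p$. Hence $E'$ does not have multiplicative reduction at $p$. Thus $p \nmid z$, and both curves have good reduction at $p$. For each of them, the image of the local Kummer map is the flat cohomology group $H^1$ of the $p$-torsion group scheme over $\Z_p$. Since $p>2$, the isomorphism \eqref{E:isoW} extends to these group schemes by Raynaud's theorem \cite{Raynaud}. So it identifies the two images.

We conclude that $\kappa \in \Sel_p(W/\Q)=0$, that is, $P \in pE'(\Q)$.

It remains to see that $P$ has infinite order. By Lemma~\ref{L:traces}, the reductions of $E'$ at $5$ and $7$ have the same number of points as those of $W$, namely $6$ and $9$. So if $P$ were torsion it would have order $3$, and $2P$ would have $X$-coordinate $0$. But that coordinate is $(3y/2x)^2 \neq 0$.
\end{proof}

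For a place $v$ of $\Q$ put $J_v=\log\max(1,|j(E')|_v)$, and set
\[
 h=\sum_v J_v = J_\infty + p\log|z|, \qquad J=\max_v J_v \geq p\log 5.
\]
We normalize $\hhat$ so that $\hhat(R)-\frac12 h_{\mathrm{Weil}}(X(R))$ is bounded. By Silverman's estimate \cite{SilDiff}, this difference is at most $\frac1{12}h+\frac1{12}\log|\Delta(E')|+1.07$. Since $X(P)=0$ and $\Delta(E')=-2^{12}3^3z^p$, we get $\hhat(P) \leq h$. Therefore
\begin{equation} \label{E:small}
 0<\hhat(Q) \leq h/p^2 .
\end{equation}
We combine this with the averaging method of Hindry--Silverman \cite{HS}.

\begin{lemma} \label{L:spread}
There is an absolute constant $C$ such that $J \leq C\,p^{-2/3}\,h$.
\end{lemma}

\begin{proof}
Let $B$ be the function on $\R/\Z$ given by $B(s)=s^2-s+\frac16$ on $[0,1]$. Write $\hhat=\sum_v\lambda_v$ as a sum of N\'eron local heights, normalized as in \cite[Chapter~VI]{SilII}. For each $v$ there is a homomorphism $s_v \colon E'(\Q) \to \R/\Z$ such that
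\begin{equation} \label{E:local}
 \lambda_v(R) \geq \tfrac12 B(s_v(R))\,J_v - c_v \qquad \text{for all } R \neq O,
\end{equation}
where $c_v=0$ for finite $v$ and $c_\infty$ is an absolute constant. This follows from \cite[Theorems VI.3.4, VI.4.1 and VI.4.2]{SilII}. Indeed, if $v$ is finite and $J_v=0$, then $\lambda_v \geq 0$ and we take $s_v=0$. Otherwise we uniformize $E'$ by $\mathbb{G}_m/q_v^\Z$ over $\overline{\Q}_v$ and take $s_v(u)=\log|u|_v/\log|q_v|_v$. At infinity we choose $|q_\infty| \leq e^{-\pi\sqrt3}$, so that $J_\infty+\log|q_\infty|$ is bounded absolutely.

Put $\theta=J/h \leq 1$ and $M=\lceil 12/\theta\rceil+1 \leq 14/\theta$. Choose a place $w$ with $J_w=J$. Among the distinct points $kQ$ with $0 \leq k<6M$, we can find $R_1,\dots,R_M$ whose images under $s_w$ lie in an interval of length $1/6$. Then
\[
 B(s_w(R_i-R_j)) \geq B(1/6)=1/36 \qquad \text{for all } i \neq j.
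\]
The Fourier coefficients of $B$ are non-negative and $B(0)=1/6$. So at every other place $v$ we have
\[
 \sum_{i \neq j} B(s_v(R_i-R_j)) \geq -M/6 .
\]
We now sum \eqref{E:local} over all $v$ and average over the $M(M-1)$ points $R_i-R_j$ with $i \neq j$. Each of these points has height at most $36M^2\hhat(Q)$, so
\[
 36M^2\,\hhat(Q) \;\geq\; \frac{J}{72}-\frac{h}{12(M-1)}-c_\infty \;\geq\; \frac{J}{144}-c_\infty .
\]
Since $J \geq p\log5$, the right-hand side is at least $J/288=\theta h/288$ once $p$ exceeds an absolute constant. For such $p$, inequality \eqref{E:small} gives
\[
 \theta^3 \leq 288\cdot36\cdot14^2\,p^{-2}.
\]
The finitely many smaller $p$ are covered by enlarging $C$, because $\theta \leq 1$.
\end{proof}

We can now finish the proof of Theorem~\ref{T:prime}. Let $k \geq 1$ be the number of distinct prime factors of $z$. Then $h \leq (k+1)J \leq 2kJ$, so Lemma~\ref{L:spread} gives $k \geq p^{2/3}/(2C)$. This proves (2).

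For large $p$ the same lemma gives $J_\infty \leq h/2$, so $\log|\Delta_{\min}(E')| \geq p\log|z| \geq h/2$. By \eqref{E:small}, the non-torsion point $Q$ then satisfies
\[
 \hhat(Q) \leq 2p^{-2}\log|\Delta_{\min}(E')| .
\]
This contradicts Lang's height conjecture as soon as $p^2>2/c_0$. \qed

\section{The multiplier at primes with non-abelian inertia} \label{S:crit}

Let $\ell \in \{2,3\}$ and let $\mathcal{C}$ be the elliptic curve over $\Fbar_\ell$ with $j=0$. It is the only elliptic curve over $\Fbar_\ell$ whose automorphism group $A$ is non-abelian. For $\ell=2$ we have $A \simeq \SL_2(\F_3)$. For $\ell=3$ the group $A$ is dicyclic of order $12$, and its abelianization $A^{\mathrm{ab}}$ is cyclic of order $4$ (see \cite[Appendix~A]{SilI}). The non-abelian subgroups of $A$ are $A$ itself and, when $\ell=2$, its quaternion subgroup of order $8$.

The following lemma is proved in Section~\ref{S:group}.

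\begin{lemma} \label{L:aut}
Let $H \subset A$ be a non-abelian subgroup and let $\alpha \in \Aut(H)$. Then there is $g \in \End(\mathcal{C})$ of degree $1$ or $\ell$ such that $gu=\alpha(u)g$ for all $u \in H$.

If $\ell=3$, then $\deg g=1$ if and only if $\alpha$ acts trivially on $A^{\mathrm{ab}}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:crit}]
If $E$ had potentially multiplicative reduction, then $I_\ell$ would act on $E[p]$ through the abelian group of matrices $\pm\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$. So $E$ has potentially good reduction.

We use the results of Serre--Tate \cite[\S2]{ST}. The field $L=\Q_\ell^{\mathrm{un}}(E[p])=\Q_\ell^{\mathrm{un}}(F[p])$ is independent of $p \geq 5$, and both curves have good reduction over $L$. The non-abelian group $\Phi=\Gal(L/\Q_\ell^{\mathrm{un}})$ acts faithfully on both special fibres, so we may identify each of them with $\mathcal{C}$. This gives embeddings
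\[
 \gamma_E,\ \gamma_F \colon \Phi \longrightarrow A .
\]
For every $p \geq 5$, reduction identifies the $\Phi$-module $E[p]$ with $\mathcal{C}[p]$, on which $\Phi$ acts through $\gamma_E$. This identification preserves the Weil pairing. The same holds for $F$.

A non-abelian subgroup of $A$ is determined by its order, so $\gamma_E$ and $\gamma_F$ have the same image $H$. Apply Lemma~\ref{L:aut} to $\alpha=\gamma_F\circ\gamma_E^{-1}$ and put $m_\ell=\deg g$. For every $p \geq 5$, the endomorphism $g$ induces an isomorphism of $I_\ell$-modules $E[p] \to F[p]$ with multiplier $m_\ell$. The module $E[p]$ is absolutely irreducible, because $\Phi$ is non-abelian of order prime to $p$ and acts faithfully. So any other isomorphism differs from this one by a scalar, which changes the multiplier by a square. This proves (1).

Now let $\ell=3$, so that $[L:\Q_3^{\mathrm{un}}]=12$. The action of $A$ on the invariant differential of $\mathcal{C}$ gives a character $\tau \colon A^{\mathrm{ab}} \to \Fbar_3^\times$. It is injective, because $\tau(-1)=-1$. By Lemma~\ref{L:aut}, we have $m_3=1$ if and only if $\tau\circ\gamma_E=\tau\circ\gamma_F$.

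Let $\pi$ be a uniformizer of $L$. The tame character $\eta(\sigma)=\sigma(\pi)/\pi \bmod \pi$ of $\Phi$ has order $4$. Take a Weierstrass model of $E$ over $\Q_3$. A change of variables leading to a model with good reduction over $L$ multiplies the invariant differential by some $u \in L^\times$, and $u^{12}/\Delta(E)$ is a unit. Thus $u$ is a unit times $\pi^{v_3(\Delta(E))}$. The automorphism $\gamma_E(\sigma)$ multiplies the differential of the special fibre by $u/\sigma(u) \bmod \pi$. Hence
\[
 \tau\circ\gamma_E=\eta^{-v_3(\Delta(E))}, \qquad \text{and likewise} \qquad \tau\circ\gamma_F=\eta^{-v_3(\Delta(F))}.
\]
This proves (2).
\end{proof}

\subsection{Endomorphisms of the supersingular curve} \label{S:group}

The ring $D=\End(\mathcal{C})\otimes\Q$ is a quaternion algebra over $\Q$ whose reduced norm is the degree. Every non-abelian subgroup of $A$ spans $D$.

\begin{proof}[Proof of Lemma~\ref{L:aut}]
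We first find $g_0 \in \End(\mathcal{C})$ of degree $\ell$ which normalizes $H$ in $D^\times$.

Let $\ell=3$. Then $H=A$ is generated by elements $\omega$ and $i$ with $\omega^2+\omega+1=0$, $i^2=-1$ and $i\omega=\omega^2i$. The element $g_0=\omega-\omega^2$ has square $-3$, so it has degree $3$. It commutes with $\omega$ and anticommutes with $i$. Hence it normalizes $A$ and acts on $A^{\mathrm{ab}}$ by inversion. An automorphism of $A$ sends $\omega$ to one of the two elements of order $3$, and $i$ to one of the six elements of order $4$. So $\#\Aut(H) \leq 12=\#A$.

Let $\ell=2$, and write the quaternion subgroup of $A$ as $\{\pm1,\pm i,\pm j,\pm k\}$. Endomorphisms have integral reduced trace, so each element of $A$ has coordinates in $\frac12\Z$ in the basis $1,i,j,k$. It also has norm $1$. Hence the other sixteen elements of $A$ are $\frac12(\pm1\pm i\pm j\pm k)$. The element $g_0=1+i$ has degree $2$, and conjugation by it sends $(i,j,k)$ to $(i,k,-j)$. So it normalizes both possible groups $H$. For both of them $\Aut(H) \simeq S_4$, so $\#\Aut(H)=24=\#A$.

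In either case, all $2\,\#A$ elements of $A \cup Ag_0$ normalize $H$. If two of them induce the same automorphism of $H$, then their ratio is central in $D$. Comparing degrees shows that this ratio is $\pm1$. So these elements induce $\#A$ distinct automorphisms, which must be all of $\Aut(H)$. Finally, when $\ell=3$, the elements of $A$ act trivially on $A^{\mathrm{ab}}$ and those of $Ag_0$ do not.
\end{proof}

\end{document}
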